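\documentclass[11pt]{article}

\usepackage{amssymb}
\usepackage{mathtools}
\usepackage[margin=1in]{geometry}

\usepackage{titlesec}
\titleformat{\section}
{\centering\large\scshape}{\thesection.}{.5em}{}
\titleformat{\subsection}
{\large}{\thesubsection.}{.5em}{\bfseries}

\usepackage{amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\ep}{\varepsilon}
\newcommand{\half}{\tfrac12}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}

\begin{document}

\begin{center}
{\large\bf HYBRID LEVEL ASPECT SUBCONVEXITY ON $GL_n$}
\end{center}
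\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{.5em}

\begin{abstract}
We study Rankin--Selberg $L$-functions on $GL_n\times GL_m$, with $m\mid n$, as the coprime conductors $q$ and $r$ of the two forms grow. For every $n$ we prove a subconvex bound in a range around $q^m=r^n$. The bound is unconditional and allows arbitrary ramification, including prime level.
\end{abstract}

\section{Introduction}

The subconvexity problem asks for a power saving over the bound that the functional equation gives for an $L$-function on its critical line. In the level aspect it is well understood on $GL_2$, but very little is known for forms of prime level on larger groups. This paper treats the hybrid version of the problem, in which the levels of both factors of a Rankin--Selberg $L$-function vary, in arbitrary rank.

Let $\pi$ and $\sigma$ be unitary cuspidal automorphic representations of $GL_n$ and $GL_m$ over $\Q$, with central characters trivial on $\R_{>0}$. We assume that their conductors $q$ and $r$ are coprime. Let $\alpha_i(p)$ and $\beta_j(p)$ be the local parameters of their standard $L$-functions, some of which vanish at ramified primes. For $\Re s>1$ we have
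\[
L(s,\pi\times\sigma)=\prod_p\prod_{i=1}^n\prod_{j=1}^m\left(1-\frac{\alpha_i(p)\beta_j(p)}{p^s}\right)^{-1}.
\]
This $L$-function has conductor $C=q^mr^n$. When $t$ and the archimedean parameters are bounded, the convexity bound is
\[
L(\half+it,\pi\times\sigma)\ll C^{\frac14+\ep}.
\]

For $n=m=2$ and one form fixed, subconvexity is known in general by Michel and Venkatesh \cite{MV}; see Humphries and Yang \cite{HY} for a recent explicit bound. Holowinsky and Munshi \cite{HM} studied two forms on $GL_2$ with varying coprime levels, and their result was extended by Ye \cite{Ye} and by Hu, Michel and Nelson \cite{HMN}. Kumar, Munshi and Singh \cite{KMS} treated $(n,m)=(3,2)$ for levels in a certain relative range.

In arbitrary rank, power savings were obtained by Nelson \cite{Nelson} in the spectral aspect, and by Marshall \cite{Marshall} and Hu and Nelson \cite{HN} in level aspects on unitary groups. These results, like Mitra's bound \cite{Mitra} for certain symmetric squares, require that the conductor does not drop. Hu and Nelson \cite[\S1.4]{HN} single out subconvexity with conductor dropping, on $GL_3$ or higher, as an open problem. Prime level is the extreme case: if $q$ is prime, then the $L$-function above has degree $mn$, but its conductor exponent at $q$ is only $m$. The general bound of Soundararajan and Thorner \cite{ST} applies here, but saves at most a power of $\log C$. The second moment estimates on $GL_n\times GL_n$ in \cite{Blomer,Jana,DJN} keep one form fixed. Our result is the following.

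\begin{thm}\label{thm:Main}
Let $n\geq2$ and $m\mid n$. Let $\pi$ and $\sigma$ be as above, with $q\geq 2$, and put $\rho=r^{n/m}/q$. Let $\vartheta=\frac12$ if $q$ is squarefree, and $\vartheta=\frac14$ otherwise. If $t$ and the archimedean parameters of $\pi$ and $\sigma$ are at most $T$ in absolute value, then
\[
L(\half+it,\pi\times\sigma)\ll_{n,T,\ep}C^{\frac14+\ep}\left(\rho^{-\frac14}q^{-\frac{\vartheta}{2n}}+\rho^{\frac{n-1}{4(n+1)}}q^{-\frac{\vartheta}{2n(n+1)}}\right)^m.
\]
\end{thm}

For any fixed $\eta>0$, this is subconvex in the range
\[
q^{1-\frac{2\vartheta}{n}+\eta}\leq r^{n/m}\leq q^{1+\frac{2\vartheta}{n(n-1)}-\eta}.
\]
If $q$ is squarefree and $q^m\asymp r^n$, it reads
\[
L(\half+it,\pi\times\sigma)\ll C^{\frac14-\frac1{8n(n+1)}+\ep}.
\]
Taking $m=n$ gives subconvexity for every pair of cusp forms on $GL_n$ with coprime conductors of comparable size. For example, when $n=3$ and $q$ is prime, it suffices that $q^{2/3+\eta}\leq r\leq q$. Taking $m=1$ gives subconvexity for the standard $L$-function of $\pi\otimes\chi$, where $\chi$ has conductor $r$ near $q^{1/n}$. When $n=3$ and $q$ is prime, the range is $q^{2/9+\eta}\leq r\leq q^{7/18-\eta}$.

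As far as we know, for $n\geq3$ and $q$ prime no power saving was previously available anywhere in these ranges. We assume neither self-duality nor the Ramanujan conjecture. We do need both conductors to grow, and the case of fixed $\sigma$ is not reached.

\subsection{Notation}
Implied constants may depend on $n$, $T$ and $\ep$, and the small number $\ep>0$ may change from line to line. We write $e(x)=e^{2\pi ix}$, and $\phi$ for Euler's function. Vectors are rows, $e_n=(0,\ldots,0,1)$, and $(z,q)$ is the greatest common divisor of $q$ and the entries of $z$. A sum over $z\,(q)$ runs over $(\Z/q\Z)^n$. We put $g^*={}^tg^{-1}$. On $\R^n$ we use
\[
\widehat\Phi(y)=\int\Phi(x)e(-x\cdot y)\,dx,\qquad \Phi_0(x)=e^{-|x|^2},\qquad w(x)=(1+|x|)^{-n-1}.
\]

Let $G=GL_n$, let $N$ be its upper unitriangular subgroup, and let $P$ be the stabilizer of $e_n$. We give $K=G(\widehat\Z)$ volume $1$ and set $K_1(q)=\{\kappa\in K:e_n\kappa\equiv e_n \bmod q\}$. Finally, $X=SL_n(\Z)\backslash SL_n(\R)$ carries its invariant probability measure.

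\section{Outline of the Paper}

We describe the argument for $m=n$ and primes $r<q$. A newform of level $q$ may be viewed as a function $f(g,z)$ of a lattice $\Z^ng$ and a vector $z$ modulo $q$. Multiplying $z$ by a unit changes $f$ only by the nebentypus. If $f'$ is the corresponding function for $\sigma$, then the Rankin--Selberg integral reduces the problem to finding cancellation in
\[
\int_X\sum_{|zg|\leq Z}f(g,z)f'(g,z)\,dg,\qquad Z\approx\sqrt{qr}.
\]
This reduction is made in Section \ref{sec:Integral}. For $m<n$, we take $f'$ from an Eisenstein series induced from $n/m$ copies of $\sigma$.

The inner sum resembles a character sum to the factorable modulus $qr$, and we treat it by the $q$-analogue of van der Corput's method, due to Heath-Brown \cite{HB}. Cauchy's inequality removes $f'$ and leaves pairs $z_1\equiv z_2\bmod r$. When $r\approx q$ there are too few such pairs. We therefore first average over small scalars modulo $r$, using the invariance of $f'$ in the manner of Venkatesh \cite{Venkatesh}. This produces the pairs with $vz_1-uz_2=rj$, where $u,v$ are small primes and $j$ is a short vector. This step, and the diagonal $j=0$, occupy Section \ref{sec:Differencing}.

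After Poisson summation, the off-diagonal terms involve only the modulus $q$. They are made up of the complete sums
\[
\frac1{q^n}\sum_{z\,(q)}f(g,z+x)\overline{f(g,z)}\,e\left(\frac{z\cdot\xi}{q}\right).
\]
We have no formula for $f$. However, averaging over scalars modulo $q$ turns this sum into a quadratic form in $f$ whose eigenvalues are exponential sums in one variable. In Section \ref{sec:OffDiagonal} we save $q^{1/2}$ in this way, except on the hyperplanes $z\cdot\xi\equiv0\bmod q$.

It remains to know that $|f|^2$ has little mass on these hyperplanes and in the cusp of $X$. Both facts follow from the Rankin--Selberg theory of $\pi\times\widetilde\pi$, as we show in Section \ref{sec:MeanValues}. The contribution of the cusp is then bounded in Section \ref{sec:Cusp}.

\section{The Integral Representation}\label{sec:Integral}

We use two general facts about $\pi$, and likewise about $\sigma$. By \cite{LRS,MS},
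\begin{equation}\label{eq:LRS}
|\alpha_i(p)|\leq p^{\frac12-\frac1{n^2+1}}
\end{equation}
for all $p$, and the analogous bound holds at infinity. Also, $L(s,\pi\times\widetilde\pi)$ has nonnegative coefficients \cite{HR}, and by Li \cite[Theorem 2]{Li},
\begin{equation}\label{eq:Li}
L(1+\ep,\pi\times\widetilde\pi)\ll q^\ep.
\end{equation}

\subsection{The Choice of Automorphic Forms}

Put $k=n/m$ and $q'=r^k$. Choose distinct $t_1,\ldots,t_k\in[-1,1]$ with sum $0$, and let $\pi'$ be the representation of $G(\A)$ induced from $\sigma|\det|^{it_1}\otimes\cdots\otimes\sigma|\det|^{it_k}$. It is irreducible and unitary, it has conductor $q'$, and
\begin{equation}\label{eq:Product}
L(s,\pi\times\pi')=\prod_{a=1}^kL(s+it_a,\pi\times\sigma).
\end{equation}
If $k=1$, then $\pi'=\sigma$. If $k>1$, we realize $\pi'$ by Eisenstein series, which are holomorphic on the unitary axis. Their Whittaker coefficients are products of local Whittaker functions divided by the partial $L$-values of $\sigma\times\widetilde\sigma$ at $1+it_a-it_b$, $a<b$ (see \cite{Shahidi}). These values are finite, so the Whittaker coefficient is not identically zero on $\pi'$. All our estimates will be uniform in the $t_a$.

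Let $\psi$ be the standard character of $\Q\backslash\A$. We take $\varphi\in\pi$ and $\varphi'\in\pi'$ with Whittaker coefficients $W\prod_pW_p$ and $W'\prod_pW_p'$, relative to $\psi$ and $\bar\psi$ respectively. The archimedean factors $W,W'$ are chosen in Lemma \ref{lem:Archimedean}.

For $W_p$ we take the newvector of \cite{JPSS1} with $W_p(1)=1$, so that $\varphi$ is fixed by $K_1(q)$. Write $p^\lambda=\operatorname{diag}(p^{\lambda_1},\ldots,p^{\lambda_n})$, let $\delta$ be the modulus character of the Borel subgroup, and let $s_\lambda$ be the Schur polynomial, taken to be $0$ unless $\lambda_1\geq\cdots\geq\lambda_n$. By \cite[Theorem 4.1]{Miyauchi} or \cite{Matringe},
\begin{equation}\label{eq:Shintani}
W_p(p^\lambda)=\delta^{\frac12}(p^\lambda)s_\lambda(\alpha(p))\qquad(\lambda_n=0).
\end{equation}
At unramified primes this holds for every $\lambda$, by Shintani's formula.

Fix a prime $\ell\nmid qr$ with $\ell\ll\log qr$. For $p\neq\ell$, let $W'_p$ be the normalized newvector of $\pi'_p$, with parameters $\alpha'(p)$. At $\ell$ we use an oldform. Let $\gamma_1,\ldots,\gamma_n$ be the Satake parameters of $\pi'_\ell$. By Reeder \cite{Reeder}, for each symmetric polynomial $F(x_1,\ldots,x_{n-1})$ of degree at most $c$ in each variable, there is a $K_1(\ell^c)$-fixed $W'_\ell$ with
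\[
\sum_{\lambda_n=0}\delta^{-\frac12}(\ell^\lambda)W'_\ell(\ell^\lambda)s_\lambda(x_1,\ldots,x_{n-1},0)=F(x)\prod_{i,j}(1-\gamma_ix_j)^{-1}.
\]
We take $F=\prod_{i,j}(1-\gamma_ix_j)$ and $c=n$. Then $W_\ell'$ satisfies \eqref{eq:Shintani} with the parameters $\alpha'(\ell)=(0,\ldots,0)$, and $\varphi'$ is fixed by $K_1(R)$, where
\[
R=q'\ell^n.
\]
This choice lets us treat $\varphi'$ as a cusp form.

\begin{lem}\label{lem:Cuspidal}
If $x\in G(\A)$ and $e_nx_\ell\in e_n+\ell^n\Z_\ell^n$, then the constant term of $\varphi'$ along every proper standard parabolic subgroup vanishes at $x$.
\end{lem}

\begin{proof}
Since $\varphi'$ is fixed by $K_1(R)$, we may assume that $x_\ell\in P(\Q_\ell)$. By \eqref{eq:Shintani}, the restriction of $W'_\ell$ to $P(\Q_\ell)$ has compact support modulo $N(\Q_\ell)$. Restriction to $P(\Q_\ell)$ is injective on the Whittaker model, so the $P(\Q_\ell)$-span of $W'_\ell$ embeds in the compactly induced representation $\operatorname{ind}_N^P\bar\psi$. The latter is the restriction to $P(\Q_\ell)$ of any supercuspidal representation (see \cite{BZ} for both facts). Hence this span has no nonzero linear form invariant under the unipotent radical of a proper standard parabolic subgroup. The constant term, as a function of the component at $\ell$, is such a form.
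\end{proof}

For $z\in\Z^n$ with $(z,q)=1$, choose $\kappa\in K$ with $z\kappa\equiv e_n\bmod q$ and put $\varphi_z=\pi(\kappa)\varphi$. This does not depend on the choice of $\kappa$. Put $\varphi_z=0$ if $(z,q)>1$, and define
\[
f(g,z)=\varphi_z(g)\qquad(g\in SL_n(\R)).
\]
Then $f$ has period $q$ in $z$, and $f(\gamma g,z\gamma^{-1})=f(g,z)$ for $\gamma\in SL_n(\Z)$. The central character gives a Dirichlet character $\omega$ modulo $q$ such that
\begin{equation}\label{eq:Homogeneous}
f(g,uz)=\omega(u)f(g,z)\qquad\text{for }(u,q)=1.
\end{equation}
We define $f'$ and $\omega'$ in the same way from $\varphi'$, with $R$ in place of $q$. Both $f$ and $f'$ vanish at $z=0$.

\subsection{Unfolding}

For a Schwartz function $\Phi$ on $\R^n$, let
\[
S(Z)=\int_X\sum_{z\in\Z^n}f(g,z)f'(g,z)\Phi\left(\frac{zg}Z\right)dg
\]
and
\[
\Psi(s,W,W',\Phi)=\int_{N(\R)\backslash G(\R)}W(x)W'(x)\Phi(e_nx)|\det x|^s\,dx.
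\]
We normalize measures by writing elements of $G(\Q)\backslash G(\A)$ as $Z^{-1}g\kappa$, with $Z>0$ and $(g,\kappa)\in SL_n(\Z)\backslash(SL_n(\R)\times K)$, and using $Z^{-1}dZ\,dg\,d\kappa$.

\begin{lem}\label{lem:Unfolding}
For $\Re s$ large,
\[
\int_0^\infty S(Z)Z^{-ns}\frac{dZ}Z=\Psi(s,W,W',\Phi)\prod_p\prod_{i,j}\left(1-\frac{\alpha_i(p)\alpha_j'(p)}{p^s}\right)^{-1}.
\]
For $\Phi=\Phi_0$ and real $s>1$, the corresponding identity holds with $(\varphi,\varphi')$ replaced by $(\varphi,\overline{\varphi})$ or $(\varphi',\overline{\varphi'})$.
\end{lem}

\begin{proof}
Let $D=qR$, $q$ or $R$ in the three cases. Let $\Theta$ be the function on $\A^n$ with archimedean component $\Phi$ and with finite component the indicator function of $e_n+D\widehat\Z^n$ divided by $\operatorname{vol}K_1(D)$. Integrating over $\kappa$ shows that the left side equals
\[
\int_{G(\Q)\backslash G(\A)}\varphi(x)\varphi'(x)\sum_{0\neq z\in\Q^n}\Theta(zx)|\det x|^s\,dx.
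\]
We unfold to $P(\Q)\backslash G(\A)$ and then to $N(\A)\backslash G(\A)$, as in \cite[\S4]{JS}. For this it is enough that one of the two forms is cuspidal. For the pair $(\varphi',\overline{\varphi'})$ the integrand is nonnegative, and the second unfolding consists of Parseval's identity along the successive columns of $N$. The zero frequencies vanish on the support of $\Theta(e_nx)$, by Lemma \ref{lem:Cuspidal}, so the same formula results.

By the Iwasawa decomposition and \eqref{eq:Shintani}, the local integral at $p$ is
\[
\sum_\lambda s_\lambda(\alpha(p))s_\lambda(\alpha'(p))p^{-(\lambda_1+\cdots+\lambda_n)s},
\]
where $\lambda_n\geq0$ if $p\nmid D$ and $\lambda_n=0$ if $p\mid D$. If $p\mid D$, one of the two parameter vectors has a zero entry, so the terms with $\lambda_n>0$ vanish and may be restored. Cauchy's identity for Schur polynomials finishes the proof.
\end{proof}

We write $\widetilde W(x)=W(w_0x^*)$, where $w_0$ is the antidiagonal permutation matrix.

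\begin{lem}\label{lem:Archimedean}
There are a number $\eta_0>0$ and a finite set of Schwartz functions, depending only on $n$ and $T$, with the following property. We can choose $W$, $W'$, and $\Phi$ from this set, so that $|\Psi(s,W,W',\Phi)|\gg1$ for $|s-\half-it|\leq\eta_0$, and
\begin{equation}\label{eq:ArchBound}
\Psi(s,W_0,\overline{W_0},\Phi_0)\ll1\qquad(1\leq s\leq2)
\end{equation}
for each $W_0\in\{W,W',\widetilde W,\widetilde W'\}$.
\end{lem}

\begin{proof}
Each of $\pi_\infty,\pi'_\infty$ is induced from a discrete series representation of a Levi subgroup, twisted by a complex parameter. The discrete data lie in a finite set, and we fix them. The parameters $\nu,\nu'$ lie in a compact set on which the real parts of their entries are at most $\frac12-\frac1{n^2+1}$ in absolute value. On this set the induced representations are irreducible.

A fixed $O(n)$-finite vector in the compact picture has a Jacquet integral $W_\nu$ that is holomorphic in $\nu$. By Jacquet \cite[\S2]{Jacquet}, the ratio of $\Psi(s,W_\nu,W'_{\nu'},\Phi)$ to the archimedean $L$-factor is entire in $s$. At any given $(s,\nu,\nu')$ it is nonzero for some choice of the two vectors and $\Phi$. The ratio is also continuous in $(s,\nu,\nu')$. Indeed, for $\Re s$ large this follows from locally uniform convergence, for $-\Re s$ large from the local functional equation, and in between from Cauchy's formula applied to $e^{s^2}$ times the ratio.

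By compactness, finitely many choices suffice to make the ratio $\gg1$ on a disc of fixed radius about $\half+it$. The reciprocal of the $L$-factor is bounded there, which gives the lower bound. The integrals in \eqref{eq:ArchBound} converge for $s\geq1$ by \cite[\S3]{JS}. They are bounded by the same continuity, since their $L$-factors have no poles with $\Re s>1-\frac2{n^2+1}$.
\end{proof}

\subsection{Approximate Functional Equation}

In the rest of the paper we prove the following estimate.

\begin{prop}\label{prop:Main}
Suppose that $W$ and $W'$ satisfy \eqref{eq:ArchBound}, and fix $\Phi$. Then $S(Z)\ll(qR)^\ep Z^n$ for $Z\leq1$. For all $Z,U\geq1$,
\[
|S(Z)|^2\ll(qRUZ)^\ep Z^n\left(\frac{R^n}U+U^nq^{n-\vartheta}+\frac{Z^n}q\right).
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:Main}]
Put $Q=\sqrt{qq'}$, so that $\pi\times\pi'$ has conductor $Q^{2n}$. Take $W,W',\Phi$ from Lemma \ref{lem:Archimedean}, and let
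\[
\Lambda(s)=\Psi(s,W,W',\Phi)L(s,\pi\times\pi'),\qquad E(s)=L(s,\pi_\ell\times\pi'_\ell)^{-1}.
\]
The right side of the identity in Lemma \ref{lem:Unfolding} is $\Lambda(s)E(s)$. Define $\widetilde\Lambda$, $\widetilde E$ and $\widetilde S$ in the same way from $\widetilde\pi,\widetilde\pi',\widetilde W,\widetilde W'$ and $\widehat\Phi$. Proposition \ref{prop:Main} applies to $\widetilde S$ as well.

Since $q>1$ is coprime to $r$, both $L(s,\pi\times\pi')$ and $\Lambda(s)$ are entire, with polynomial growth in vertical strips. The global and archimedean functional equations \cite{JPSS2,Jacquet} give
\[
\Lambda(s)=cQ^{n(1-2s)}\widetilde\Lambda(1-s),\qquad|c|=1.
\]
Let $J(s)=\Lambda(s)E(s)\widetilde E(1-s)$ and $|s-\half-it|\leq\ep\leq\eta_0$. For $A$ large,
\[
J(s)=\frac1{2\pi i}\int\limits_{(A)}\left(J(s+u)Q^{nu}+J(s-u)Q^{-nu}\right)e^{u^2}\frac{du}u.
\]
We apply the functional equation to the second term and insert Lemma \ref{lem:Unfolding}. This gives
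\[
J(s)=\int_0^\infty\frac{S(Z)}{Z^{ns}}V_1\left(\frac ZQ\right)\frac{dZ}Z+cQ^{n(1-2s)}\int_0^\infty\frac{\widetilde S(Z)}{Z^{n(1-s)}}V_2\left(\frac ZQ\right)\frac{dZ}Z,
\]
where
\[
V_1(y)=\frac1{2\pi i}\int\limits_{(1)}\widetilde E(1-s-u)y^{-nu}e^{u^2}\frac{du}u,
\]
and $V_2$ has $E(s-u)$ in place of $\widetilde E(1-s-u)$. Moving the contour to $\Re u=-1$ when $y<1$, we see that $V_i(y)\ll\ell^{O(1)}(1+y)^{-n}$. Proposition \ref{prop:Main} now gives
\begin{equation}\label{eq:JBound}
|J(s)|^2\ll(QU)^\ep\left(\frac{q'^n}U+U^nq^{n-\vartheta}\right).
\end{equation}
We have dropped the term $Q^n/q$, which is at most the geometric mean of the other two.

The function $E(s)\widetilde E(1-s)$ is a product of $2n^2$ factors of the form $1-\beta\ell^{\pm s}$. Each has $O(\log\ell)$ zeros in a unit disc, and is $\gg\min(1,d)$ at distance $d$ from its zeros. Hence there is a circle about $\half+it$, of radius at most $\ep$, on which the product is $\gg(\log\ell)^{-2n^2}$. By Lemma \ref{lem:Archimedean} and the maximum principle, \eqref{eq:JBound} holds with $L(\half+it,\pi\times\pi')$ in place of $J(s)$.

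Finally, take $U=\max\big(1,(q'^nq^{\vartheta-n})^{1/(n+1)}\big)$ and let the $t_a$ tend to $0$ in \eqref{eq:Product}. Since $\rho=q'/q$, we obtain
\[
|L(\half+it,\pi\times\sigma)|^{2k}\ll(qq')^{\frac n2+\ep}\left(\rho^{-\frac n2}q^{-\vartheta}+\Big(\rho^{\frac{n(n-1)}2}q^{-\vartheta}\Big)^{\frac1{n+1}}\right).
\]
As $C=(qq')^m$, this is the theorem.
\end{proof}

\section{Mean Value Estimates}\label{sec:MeanValues}

In both lemmas of this section it suffices to treat the weight $\Phi_0$ in place of $w$, because
\[
w(x)\ll\sum_{i\geq0}2^{-i(n+1)}\Phi_0(2^{-i}x).
\]

\begin{lem}\label{lem:Ball}
For $Y>0$, we have
\[
\int_X\sum_{z\in\Z^n}\left(|f(g,z)|^2+|f'(g,z)|^2\right)w\left(\frac{zg}Y\right)dg\ll(qR)^\ep Y^{n+\ep}.
\]
\end{lem}

\begin{proof}
Let $I(Y)$ be the integral with weight $\Phi_0$, and let $s=1+\ep/n$. Since $I$ is increasing,
\[
I(Y)Y^{-ns}\ll\int_0^\infty I(Z)Z^{-ns}\frac{dZ}Z.
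\]
We evaluate the right side by Lemma \ref{lem:Unfolding}. The archimedean factors are $O(1)$ by \eqref{eq:ArchBound}, and each Euler factor is $O(1)$ by \eqref{eq:LRS}. The products over $p\nmid qR$ are at most $L(s,\pi\times\widetilde\pi)$ and $L(s,\sigma\times\widetilde\sigma)^{k^2}$. The lemma follows from \eqref{eq:Li}.
\end{proof}

By Cauchy's inequality, this proves the first assertion of Proposition \ref{prop:Main}. The next lemma is where we need $\pi$ to be cuspidal. Put
\[
\widehat f(g,\xi)=q^{-\frac n2}\sum_{z\,(q)}f(g,z)e\left(\frac{z\cdot\xi}q\right).
\]

\begin{lem}\label{lem:Hyperplane}
For $Y>0$, we have
\begin{align}
\int_X\frac1{q^n}\sum_{z\,(q)}|f(g,z)|^2\sum_{0\neq\xi\in\Z^n}(z\cdot\xi,q)\,w\left(\frac{\xi g^*}Y\right)dg&\ll q^\ep Y^n,\label{eq:Hyper1}\\
\int_X\frac1{q^n}\sum_{\xi\,(q)}|\widehat f(g,\xi)|^2\sum_{0\neq j\in\Z^n}(j\cdot\xi,q)\,w\left(\frac{jg}Y\right)dg&\ll q^\ep Y^n.\label{eq:Hyper2}
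\end{align}
\end{lem}

\begin{proof}
Let $c(a)\geq0$ be the coefficients of $L(s,\pi\times\widetilde\pi)$. We first show that
\begin{equation}\label{eq:Coefficients}
\sum_{a\leq y}c(a)\ll q^\ep y\qquad(y>0).
\end{equation}
By the convexity bound, $\sum_ac(a)e^{-a/y}=c_0y+O(q^By^{1/2})$, where $c_0$ is the residue at $s=1$ and $B$ depends only on $n$. For $y\leq q^{2B}$ this sum is $\ll q^\ep y$ by \eqref{eq:Li}. Taking $y=q^{2B}$ gives $c_0\ll q^\ep$, which covers the larger $y$.

Now let $\varphi_0$ be any form in $\pi$ or $\widetilde\pi$ that is fixed by $G(\Z_p)$ for all $p\nmid q$. Let $\Theta\geq0$ be a Schwartz--Bruhat function on $\A^n$ whose component at each $p\nmid q$ is the indicator function of $\Z_p^n$. Put
\[
I(Z)=\int_X\int_K|\varphi_0(g\kappa)|^2\sum_{0\neq z\in\Q^n}\Theta(zZ^{-1}g\kappa)\,d\kappa\,dg.
\]
Unfolding as in Lemma \ref{lem:Unfolding}, we find that for every measurable $h\geq0$,
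\begin{equation}\label{eq:Measure}
\int_0^\infty I(Z)h(Z^n)\frac{dZ}Z=\int_0^\infty\sum_{(a,q)=1}c(a)h\left(\frac ay\right)d\mu(y).
\end{equation}
Here $\mu$ is the image under $|\det|$ of the positive measure $|W_{\varphi_0}(x)|^2\Theta(e_nx)\,dx$ on $\prod_{v\mid q\infty}N(\Q_v)\backslash G(\Q_v)$.

Poisson summation and the rapid decay of $\varphi_0$ give $I(Z)\sim Z^n\|\varphi_0\|^2\int\Theta$ as $Z\to\infty$. Take $h(x)=x^{-s}$ in \eqref{eq:Measure}, and let $s$ decrease to $1$. If $c_1>0$ is the residue of $\sum_{(a,q)=1}c(a)a^{-s}$ at $s=1$, we obtain
\begin{equation}\label{eq:Residue}
\|\varphi_0\|^2\int_{\A^n}\Theta=nc_1\int_0^\infty y\,d\mu(y).
\end{equation}
Apply this first with $\varphi_0=\varphi$ and with the $\Theta$ used for $(\varphi,\overline\varphi)$ in Lemma \ref{lem:Unfolding}. Then $\int\Theta\asymp1$, and $\int y\,d\mu$ is the product of the local integrals at $v\mid q\infty$, evaluated at $s=1$. By \eqref{eq:LRS} and \eqref{eq:ArchBound} this product is $\ll q^\ep$. Thus $\|\varphi\|^2\ll q^\ep c_1$.

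Next, let $d\mid q$. Take for $\Theta$ the product of $\Phi_0(x/Y)$ and the indicator function of $\{x\in\widehat\Z^n:d\mid x_n\}$, so that $\int\Theta\asymp Y^n/d$ and $I$ is increasing. Suppose that $\|\varphi_0\|=\|\varphi\|$. Using \eqref{eq:Measure} with $h$ the indicator function of $[1,2]$, and then \eqref{eq:Coefficients} and \eqref{eq:Residue}, we get
\begin{equation}\label{eq:IBound}
I(1)\ll q^\ep\int_0^\infty y\,d\mu(y)\ll\frac{q^\ep Y^n}d.
\end{equation}

To prove \eqref{eq:Hyper1}, take $\varphi_0(x)=\varphi(x^*)$, which lies in $\widetilde\pi$. With $z=e_n\kappa^{-1}$, we have $\varphi_0(g^*\kappa^*)=f(g,z)$, and the last entry of $\xi\kappa^*$ is $z\cdot\xi$. As $\kappa$ varies, $z$ is uniformly distributed over the primitive vectors modulo $q$. Hence \eqref{eq:IBound} gives
\[
\int_X\frac1{q^n}\sum_{z\,(q)}|f(g,z)|^2\sum_{\substack{\xi\neq0\\ d\mid z\cdot\xi}}\Phi_0\left(\frac{\xi g^*}Y\right)dg\ll\frac{q^\ep Y^n}d.
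\]
We multiply by $d$ and sum over $d\mid q$.

To prove \eqref{eq:Hyper2}, put $\widehat\varphi_\xi=q^{-n/2}\sum_{z\,(q)}e(z\cdot\xi/q)\varphi_z$. Since $\pi(\kappa)\varphi_z=\varphi_{z\kappa^{-1}}$, we have $\pi(\kappa)\widehat\varphi_\xi=\widehat\varphi_{\xi\,{}^t\kappa}$. If $b>1$ divides $q$, then $x\mapsto\widehat\varphi_{be_n}(x^*)$ is a vector in $\widetilde\pi$ fixed by $K_1(q/b)$. It vanishes because $\widetilde\pi$ has conductor $q$. Thus $\widehat\varphi_\xi=0$ unless $(\xi,q)=1$, and Parseval's identity gives $\|\widehat\varphi_{e_n}\|=\|\varphi\|$. We take $\varphi_0=\widehat\varphi_{e_n}$ in \eqref{eq:IBound}. With $\xi=e_n\,{}^t\kappa$, we have $\varphi_0(g\kappa)=\widehat f(g,\xi)$, and the last entry of $j\kappa$ is $j\cdot\xi$. We conclude as before.
\end{proof}

\section{Differencing and the Diagonal Contribution}\label{sec:Differencing}

From now on $Z,U\geq1$, and $A\preccurlyeq B$ means $A\ll(qRUZ)^\ep B$. Let $\cU$ be the set of primes in $[U,2U]$ that do not divide $qR$. In proving Proposition \ref{prop:Main} we may enlarge $U$ by a factor $O((qR)^\ep)$, so we may assume that $|\cU|\gg U/\log U$. Put
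\[
H=\frac{UZ}R,\qquad\cG=\left\{g\in X:|\xi g^*|\geq H^{-1}\text{ for all }0\neq\xi\in\Z^n\right\},\qquad\cB=X\setminus\cG.
\]
We split the integral over $X$ accordingly, writing $S(Z)=S_\cG+S_\cB$.

Fix a Schwartz function $\Omega\geq0$ such that $\Omega\geq1$ on the unit ball and $\widehat\Omega$ is supported in the open unit ball. For $g\in\cG$, $Y\geq H$ and $x\in\R^n$, Poisson summation gives
\[
\sum_{j\in\Z^n}\Omega\left(\frac{jg+x}Y\right)=\widehat\Omega(0)Y^n.
\]
A dyadic decomposition therefore shows that
\begin{equation}\label{eq:LatticeCount}
\sum_{j\in\Z^n}w\left(\frac{jg}H\right)\ll H^n\qquad(g\in\cG).
\end{equation}
Applying the same identity to each residue class modulo $R$, and then using Lemma \ref{lem:Ball}, we also have
\begin{equation}\label{eq:fPrime}
\int_\cG\sum_{a\,(R)}|f'(g,a)|^2\,dg\ll H^{-n}\int_X\sum_{z\in\Z^n}|f'(g,z)|^2\,\Omega\left(\frac{zg}{RH}\right)dg\preccurlyeq R^n.
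\end{equation}

Let $F(g,a)=\sum_{z\equiv a\bmod R}f(g,z)\Phi(zg/Z)$. For each $u\in\cU$, the analogue of \eqref{eq:Homogeneous} for $f'$ gives
\[
S_\cG=\int_\cG\sum_{a\,(R)}f'(g,a)F(g,a)\,dg=\omega'(u)\int_\cG\sum_{a\,(R)}f'(g,a)F(g,ua)\,dg.
\]
We average over $u$, apply Cauchy's inequality in $(g,a)$, and use \eqref{eq:fPrime}. Writing
\[
\cC_{u,v}(g)=\sum_{a\,(R)}F(g,ua)\overline{F(g,va)}=\sum_{\substack{z_1,z_2\in\Z^n\\ vz_1\equiv uz_2\bmod R}}f(g,z_1)\overline{f(g,z_2)}\,\Phi\left(\frac{z_1g}Z\right)\overline{\Phi\left(\frac{z_2g}Z\right)},
\]
and noting that $\cC_{u,u}=\cC_{1,1}$, we obtain
\begin{equation}\label{eq:Cauchy}
|S_\cG|^2\preccurlyeq R^n\Bigg(\frac1U\int_\cG\cC_{1,1}(g)\,dg+\max_{\substack{u,v\in\cU\\ u\neq v}}\int_\cG|\cC_{u,v}(g)|\,dg\Bigg).
\end{equation}

In what follows, either $u=v=1$ or $u,v$ are distinct elements of $\cU$. In both cases $(u,v)=1$ and $\frac12\leq u/v\leq2$. Write $vz_1-uz_2=Rj$, and let $\cC_{u,v}=\cD_{u,v}+\cO_{u,v}$, where $\cD_{u,v}$ collects the terms with $j=0$. These have $z_1=uz$ and $z_2=vz$ for some $z\in\Z^n$. By \eqref{eq:Homogeneous} and Lemma \ref{lem:Ball},
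\begin{equation}\label{eq:Diagonal}
\int_X|\cD_{u,v}(g)|\,dg\ll\int_X\sum_{z\in\Z^n}|f(g,z)|^2\,w\left(\frac{vzg}Z\right)dg\preccurlyeq\left(\frac Zv\right)^n.
\end{equation}
So the diagonal contributes $\preccurlyeq Z^nR^n/U$ to \eqref{eq:Cauchy}. Since $RH=UZ$, the next two propositions complete the proof of Proposition \ref{prop:Main}.

\begin{prop}\label{prop:OffDiagonal}
For $u,v$ as above,
\[
\int_\cG|\cO_{u,v}(g)|\,dg\preccurlyeq H^nq^{n-\vartheta}+\frac{Z^{2n}}{qR^n}.
\]
\end{prop}

\begin{prop}\label{prop:Cusp}
We have
\[
|S_\cB|^2\preccurlyeq Z^n\left(\frac{R^n}{U^n}+q^{n-1}\right).
\]
\end{prop}

\section{Proof of Proposition \ref{prop:OffDiagonal}}\label{sec:OffDiagonal}

The proof rests on bounds for the complete sums
\[
\cA_g(x,\xi)=\frac1{q^n}\sum_{z\,(q)}f(g,z+x)\overline{f(g,z)}\,e\left(\frac{z\cdot\xi}q\right).
\]
These bounds use only \eqref{eq:Homogeneous}. Sums of the same shape occur as matrix elements of quantized cat maps. The fourth moment argument below is adapted from Kurlberg and Rudnick \cite{KR}, and the use of Weil's bound at primes goes back to \cite{DGI}. The exceptional hyperplanes correspond to the scars found by Kelmer \cite{Kelmer}.

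\subsection{Preliminary Lemmas}

For integers $a,b$, let $M_{a,b}$ be the matrix indexed by $y,y'\in\Z/q\Z$ with entries
\[
M_{a,b}(y,y')=e\left(\frac{(ay+b)\overline{(y'-y)}}q\right)
\]
if $(y'-y,q)=1$, and $0$ otherwise. Here a bar over a residue denotes its inverse modulo $q$.

\begin{lem}\label{lem:Matrix}
The operator norm of $M_{a,b}$ satisfies $\|M_{a,b}\|\ll q^{1-\vartheta+\ep}(a,b,q)^\vartheta$.
\end{lem}

\begin{proof}
Translating $y,y'$ by $y_0$ replaces $b$ by $b+ay_0$. Multiplying them by a unit $\bar\lambda$ replaces $b$ by $\lambda b$. Neither operation changes the norm. Let $d=(a,b,q)$. By the Chinese Remainder Theorem, $(b+ay_0,q)=d$ for some $y_0$. Hence $\|M_{a,b}\|=\|M_{a,b'}\|$ for each of the $\phi(q/d)$ classes $b'$ with $(b',q)=d$, and
\[
\phi(q/d)\|M_{a,b}\|^4\leq\sum_{b'\bmod q}\operatorname{tr}\Big(\big(M_{a,b'}\,{}^t\overline{M_{a,b'}}\big)^2\Big).
\]
We expand the trace and sum over $b'$. The result is at most $q^2$ times the number of quadruples of units modulo $q$ with
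\[
\lambda_1+\lambda_3\equiv\lambda_2+\lambda_4,\qquad\bar\lambda_1+\bar\lambda_3\equiv\bar\lambda_2+\bar\lambda_4.
\]
By orthogonality and the Weil--Estermann bound for Kloosterman sums \cite[Corollary 11.12]{IK}, this number is
\[
\frac1{q^2}\sum_{c,c'\bmod q}|S(c,c';q)|^4\ll q^\ep\sum_{c,c'\bmod q}(c,c',q)^2\ll q^{2+\ep}.
\]
Thus $\|M_{a,b}\|\ll q^{3/4+\ep}d^{1/4}$ for every $q$.

Suppose now that $q$ is squarefree. Then $M_{a,b}$ is the tensor product over $p\mid q$ of matrices of the same kind modulo $p$, with $a,b$ multiplied by a unit. For $p\mid d$ we use the trivial bound $p$. It remains to show that the norm modulo $p$ is at most $4\sqrt p$ when $p\nmid(a,b)$.

If $p\mid a$, the matrix is circulant. Its eigenvalues are Kloosterman sums $S(b,c;p)$, of modulus at most $2\sqrt p$. If $p\nmid a$, we translate so that $b=0$. The entries with $yy'=0$ form a matrix of Hilbert--Schmidt norm at most $\sqrt{2p}$. The other entries depend only on $y'/y$, so they define a convolution operator on $(\Z/p\Z)^\times$. Its eigenvalues are
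\[
\sum_{\lambda\neq0,1}\chi(\lambda)e\left(\frac{a\overline{(\lambda-1)}}p\right),
\]
where $\chi$ runs over the characters modulo $p$. By Weil's bound these have modulus at most $2\sqrt p$.
\end{proof}

\begin{lem}\label{lem:Complete}
For all $g$, $x$ and $\xi$, we have
\begin{align}
|\cA_g(x,\xi)|&\ll q^{-\vartheta+\ep}\frac1{q^n}\sum_{z\,(q)}|f(g,z)|^2(z\cdot\xi,q),\label{eq:A1}\\
|\cA_g(0,\xi)|&\ll q^{-1+\ep}\frac1{q^n}\sum_{z\,(q)}|f(g,z)|^2(z\cdot\xi,q),\label{eq:A2}\\
|\cA_g(x,0)|&\ll q^{-1+\ep}\frac1{q^n}\sum_{z\,(q)}|\widehat f(g,z)|^2(x\cdot z,q).\label{eq:A3}
\end{align}
\end{lem}

\begin{proof}
We suppress $g$. In the definition of $\cA$, replace $z$ by $\bar\lambda z$ for a unit $\lambda$. By \eqref{eq:Homogeneous},
\[
\cA(x,\xi)=\frac1{q^n}\sum_{z\,(q)}f(z+\lambda x)\overline{f(z)}\,e\left(\frac{\bar\lambda\,z\cdot\xi}q\right).
\]
If $x=0$, averaging over $\lambda$ gives a Ramanujan sum, which is at most $(z\cdot\xi,q)$ in modulus. This proves \eqref{eq:A2}. The same argument proves \eqref{eq:A3}, since
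\[
\cA(x,0)=\frac1{q^n}\sum_{z\,(q)}|\widehat f(z)|^2e\left(-\frac{x\cdot z}q\right)
\]
and $|\widehat f|$ is also invariant under units.

For general $x$, we replace $z$ by $z+yx$ and average over both $y$ and $\lambda$. With $y'=y+\lambda$, this gives
\[
\cA(x,\xi)=\frac1{q^{n+1}\phi(q)}\sum_{z\,(q)}\ \sum_{y,y'\bmod q}\overline{f(z+yx)}\,M_{x\cdot\xi,\,z\cdot\xi}(y,y')\,f(z+y'x).
\]
By Lemma \ref{lem:Matrix}, the inner sum is
\[
\ll q^{1-\vartheta+\ep}(x\cdot\xi,z\cdot\xi,q)\sum_{y\bmod q}|f(z+yx)|^2.
\]
Since $(x\cdot\xi,z\cdot\xi,q)$ divides $((z+yx)\cdot\xi,q)$, we obtain \eqref{eq:A1} on replacing $z$ by $z-yx$.
\end{proof}

\subsection{Poisson Summation}

Choose integers $b_1,b_2$ with $vb_1-ub_2=1$. For a given $j$, the solutions of $vz_1-uz_2=Rj$ are
\[
z_1=b_1Rj+uz,\qquad z_2=b_2Rj+vz\qquad(z\in\Z^n).
\]
By \eqref{eq:Homogeneous},
\[
f(g,z_1)\overline{f(g,z_2)}=\omega(u)\overline{\omega(v)}\,f(g,z+\bar ub_1Rj)\overline{f(g,z+\bar vb_2Rj)}.
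\]
The two shifts differ by $hj$, where $h\equiv\overline{uv}R$ is a unit modulo $q$. The smooth weight is $V_j(zg)$, where
\[
V_j(x)=\Phi\left(\frac{b_1Rjg+ux}Z\right)\overline{\Phi\left(\frac{b_2Rjg+vx}Z\right)}.
\]
Poisson summation in $z$ modulo $q$ therefore gives
\[
|\cO_{u,v}(g)|\leq\sum_{j\neq0}\sum_{\xi\in\Z^n}\left|\widehat V_j\left(\frac{\xi g^*}q\right)\right||\cA_g(hj,\xi)|.
\]

Put
\[
H_v=\frac{vZ}R\leq2H,\qquad\Xi=\frac{vq}Z.
\]
In the variable $y=(b_2Rjg+vx)/Z$, the function $V_j$ becomes $\Phi(uy/v+jg/H_v)\overline{\Phi(y)}$. This function of $y$ and each of its derivatives has $L^1$ norm $\ll w(jg/H_v)$. Integrating by parts, we conclude that
\begin{equation}\label{eq:AfterPoisson}
|\cO_{u,v}(g)|\ll\left(\frac Zv\right)^n\sum_{j\neq0}\sum_{\xi\in\Z^n}w\left(\frac{jg}{H_v}\right)w\left(\frac{\xi g^*}\Xi\right)|\cA_g(hj,\xi)|.
\end{equation}

\subsection{The Remaining Sums}

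For the terms with $\xi\neq0$ we use \eqref{eq:A1}, which does not depend on $j$. Since $g\in\cG$, the sum over $j$ is $\ll H^n$ by \eqref{eq:LatticeCount}. We then extend the integral to $X$ and apply \eqref{eq:Hyper1}. These terms contribute
\[
\preccurlyeq\left(\frac Zv\right)^nH^nq^{-\vartheta}\,\Xi^n=H^nq^{n-\vartheta}
\]
to the integral of \eqref{eq:AfterPoisson} over $\cG$.

For the terms with $\xi=0$ we use \eqref{eq:A3}. As $h$ is a unit, $(hj\cdot z,q)=(j\cdot z,q)$, and so \eqref{eq:Hyper2} applies. These terms contribute
\[
\preccurlyeq\left(\frac Zv\right)^n\frac{H_v^n}q=\frac{Z^{2n}}{qR^n}.
\]
This proves Proposition \ref{prop:OffDiagonal}. \qed

\section{Proof of Proposition \ref{prop:Cusp}}\label{sec:Cusp}

Let $\Phi_1(x)=(1+|x|^2)^{-n}$, so that $\Phi\ll\Phi_1\ll w$ and $\widehat\Phi_1\ll w$. We apply Cauchy's inequality, Lemma \ref{lem:Ball} for $f'$, and then Poisson summation modulo $q$. This gives
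\[
|S_\cB|^2\preccurlyeq Z^n\int_\cB\sum_{z\in\Z^n}|f(g,z)|^2\,\Phi_1\left(\frac{zg}Z\right)dg=Z^{2n}\int_\cB\sum_{\xi\in\Z^n}\widehat\Phi_1\left(\frac{Z\xi g^*}q\right)\cA_g(0,\xi)\,dg.
\]
By \eqref{eq:A2}, and \eqref{eq:Hyper1} with $Y=q/Z$, the terms with $\xi\neq0$ contribute $\preccurlyeq Z^nq^{n-1}$.

For the term $\xi=0$, the definition of $\cB$ shows that $\sum_{\xi\neq0}w(H\xi g^*)\gg1$ when $g\in\cB$. Hence \eqref{eq:Hyper1} with $Y=1/H$ gives
\[
Z^{2n}\int_\cB\cA_g(0,0)\,dg\preccurlyeq\frac{Z^{2n}}{H^n}=Z^n\frac{R^n}{U^n}.
\]
This proves Proposition \ref{prop:Cusp}, and with it Theorem \ref{thm:Main}. \qed

\end{document}
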